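\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\dd{\,\mathrm{d}}

\title{Positive functions that are not $Q$-curvatures:\\ an obstruction in every conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on every closed Riemannian manifold of dimension $n\geq 2k+2$ there is a smooth positive function which is not the $Q$-curvature of order $2k$ of any conformal metric. Nothing is assumed about the metric or the topology, the obstruction survives $C^2$-small perturbations of the function, and the bound on the dimension is optimal. We also obtain sign-changing functions of negative mean that cannot be prescribed in $Q$-flat classes. The main tool is an inequality for the level intervals of a solution along parallel lines, which takes the place of blow-up analysis and of the maximum principle.
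\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, let $k$ be an integer with $1\leq k<\frac n2$, and let $P=P_g$ be the conformally covariant operator of order $2k$ of Graham, Jenne, Mason and Sparling \cite{gjms}. Set
$$\alpha:=n-2k\qquad\text{and}\qquad p:=\frac{n+2k}{n-2k}.$$
Given $f\in C^\infty(M)$, we look at the problem
\begin{equation}\label{eq:problem}
\begin{cases}
Pu=f(x)u^{p},\\
u\in C^\infty(M),\quad u>0.
\end{cases}
\end{equation}

The $Q$-curvature of order $2k$ of the metric $u^{4/\alpha}g$ is $\frac2\alpha u^{-p}Pu$. Hence \eqref{eq:problem} is solvable precisely when $f$ is the $Q$-curvature of a metric conformal to $g$. For $k=1$ this is the prescribed scalar curvature problem. For $k=2$, $P$ is the Paneitz operator and the curvature is that of Branson. Our main interest is in the case $k\geq2$.

Two sources of obstructions are well known. The first one is the sign and the null space of $P$, see \cite{kw,go}. The second one is conformal symmetry: a solution satisfies $\int_M(Xf)u^{p+1}=0$ for every conformal Killing field $X$, see \cite{kw,be,dhl,dr}. This identity rules out monotone functions on the round sphere. In any other conformal class the conformal group is compact, so $Xf$ either changes sign or vanishes identically. Further nonexistence results for $k=1$ on the sphere may be found in \cite{cl,bi,mm}. In the opposite direction, there are existence theorems under positivity assumptions on $P$, when $f$ is constant or sufficiently flat at a maximum point \cite{es,gm,hy,mv}. It is thus natural to ask whether, on a manifold other than the sphere whose operator $P$ is positive, every positive function is a $Q$-curvature. We prove that this never happens if $n\geq 2k+2$.

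\begin{theorem}\label{thm:positive}
Let $n\geq 2k+2$. For every $(M,g)$ there is a positive function $f\in C^\infty(M)$ such that the problem \eqref{eq:problem} has no solution. The same is true for all smooth functions in some $C^2$-neighborhood of $f$.
\end{theorem}

In particular, in dimensions $n\geq6$ every conformal class omits an open set of positive fourth order $Q$-curvatures.

The bound on $n$ cannot be improved. Indeed, if $n=2k+1$, $P$ is positive definite, and its Green function is positive and has positive mass at every point, then \eqref{eq:problem} is solvable for every positive $f$; see \cite{es} for $k=1$ and \cite{mv} for general $k$. These hypotheses hold on the real projective space of dimension $2k+1$. For $k=2$ they hold on every five-dimensional manifold with nonnegative scalar curvature and positive $Q$-curvature that is not conformal to the round sphere \cite{gm}.

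When the kernel of $P$ consists of the constant functions, a function $f\not\equiv0$ for which \eqref{eq:problem} is solvable has to change sign. For $k=1$ it must also satisfy $\int_Mf<0$ \cite{kw}, and Escobar and Schoen \cite{es} showed that these two conditions suffice if $n=3,4$. Our second result says that they are not sufficient in higher dimensions, whatever the order.

\begin{theorem}\label{thm:null}
Assume that the kernel of $P$ is the space of constant functions and that $n>2p$, that is, $n\geq5$ if $k=1$ and $n\geq2k+4$ if $k\geq2$. Then there is a sign-changing function $f\in C^\infty(M)$ with $\int_Mf<0$ such that the problem \eqref{eq:problem} has no solution.
\end{theorem}

Both proofs start from the Pohozaev identity for a vector field $X$ that is not conformal, written in terms of the Green function. We take $f$ increasing very fast along $X$, so that the error terms are absorbed except near the zeros of $X$. At a local extremum of $f$ the field can be chosen conformal up to a harmless remainder, and this suffices for Theorem \ref{thm:null}. The difficulty in Theorem \ref{thm:positive} is that the topology of $M$ forces $f$ to have saddle points. There $X$ is far from conformal, and a solution could consist of arbitrarily many bubbles. What remains of the Pohozaev identity at a saddle is a trace-free matrix $S$ that measures the anisotropy of the solution. We show that $Se\cdot e\geq0$, up to small errors, for every direction $e$ in which $f^{-1/p}$ is concave. By carving a narrow valley in the graph of $f$ we obtain enough directions of this kind to force $S$ to be small.

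The functions that we construct have positive Laplacian at their saddle points, like those used by Malchiodi and Mayer \cite{mm} on the sphere. The inequality for $S$ rests on the fact that two intervals interact more strongly as their centers approach each other. This fact underlies the rearrangement inequality in \cite{bll} and continuous Steiner symmetrization \cite{br,chvy}. A comparison of level intervals has recently been combined with the Rellich identity in connection with the Lane--Emden conjecture, see \cite{le} and also \cite{oa}.

We do not know whether the range of dimensions in Theorem \ref{thm:null} is optimal when $k\geq2$.

\begin{problem}
Let $k\geq2$ and $2k<n\leq2k+3$, and assume that $P$ is nonnegative and that its kernel is the space of constants. Decide whether \eqref{eq:problem} is solvable for every sign-changing $f$ with $\int_Mf<0$.
\end{problem}

Section \ref{sec:green} contains the estimates for the Green function and the Pohozaev identity. In Section \ref{sec:mass} we bound the total mass of a solution, and in Section \ref{sec:lines} we derive the inequality along parallel lines. Theorems \ref{thm:positive} and \ref{thm:null} are proved in Sections \ref{sec:positive} and \ref{sec:null} respectively.

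\section{The Green function and the Pohozaev identity}\label{sec:green}

From now on $n\geq2k+2$, so that
$$2\leq\alpha\leq n-2\qquad\text{and}\qquad\frac1{p+1}=\frac{\alpha}{2n}.$$
We write $d$ for the Riemannian distance and $B_r(z)$ for geodesic balls. Integrals are taken with respect to the Riemannian measure, unless $\mathrm dx$, $\mathrm dy$ or $\mathrm d\sigma$ indicate the Euclidean volume or surface measure in a chart. In double integrals, $FF$ stands for $F(x)F(y)$, and in a chart we set $\omega:=\frac{x-y}{|x-y|}$.

Recall that $P$ is a natural, formally self-adjoint differential operator with real coefficients, that $P-(-\Delta)^k$ has order at most $2k-2$, and that
\begin{equation}\label{eq:covariance}
P_{w^{4/\alpha}g}\,v=w^{-p}P_g(wv)\qquad\text{for every smooth }w>0.
\end{equation}
Let $\Pi$ be the $L^2$-orthogonal projection onto $\ker P$, and let $G(x,y)$ be the kernel of the partial inverse of $P$. It is symmetric and smooth off the diagonal, but it need not be positive. Setting $GF:=\int_MG(\cdot,y)F(y)$, we have
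\begin{equation}\label{eq:representation}
u=\Pi u+G(Pu)\qquad\text{for all \ }u\in C^\infty(M).
\end{equation}

\begin{lemma}\label{lem:green}
There are positive constants $c_0$, $R_0$ and $C$, with $R_0$ smaller than the injectivity radius, such that in normal coordinates centered at any point the function $E(x,y):=G(x,y)-c_0|x-y|^{-\alpha}$ satisfies
\begin{equation}\label{eq:local}
|E|+|x-y|\,|\nabla_yE|+(|x|+|y|)\,|(\nabla_x+\nabla_y)E|\leq C\,\frac{|x|^2+|y|^2}{|x-y|^{\alpha}}\qquad\text{if \ }|x|,|y|\leq R_0.
\end{equation}
Moreover, on $M\times M$,
\begin{equation}\label{eq:global}
C^{-1}d^{-\alpha}-C\leq G\leq Cd^{-\alpha}\qquad\text{and}\qquad|\nabla G|\leq Cd^{-\alpha-1}.
\end{equation}
\end{lemma}

\begin{proof}
In a chart, $G(x,y)\dd y$ is the kernel of a classical pseudodifferential operator of order $-2k$. Write $G(x,y)=K(x,x-y)$. The standard description of such kernels \cite[Chapter 7]{t} gives
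$$K(x,\zeta)=K_0(x,\zeta)+K_1(x,\zeta)+\ell(x)\log|\zeta|+K_2(x,\zeta).$$
Here $K_0(x,\zeta)=c_0(g_{ij}(x)\zeta^i\zeta^j)^{-\alpha/2}$, the function $K_1$ is smooth for $\zeta\neq0$ and homogeneous of degree $1-\alpha$ in $\zeta$, the coefficient $\ell$ vanishes if $\alpha>2$, and
$$|K_2|+|\nabla_xK_2|+|\zeta|\,|\nabla_\zeta K_2|\leq C|\zeta|^{2-\alpha}.$$
By compactness, the bounds are uniform with respect to the normal chart. Since $P-(-\Delta)^k$ has order at most $2k-2$, the second term of the symbol is linear in the first derivatives of the metric. As $g_{ij}=\delta_{ij}+O(|x|^2)$, it follows that
$$K_0(0,\zeta)=c_0|\zeta|^{-\alpha},\qquad\nabla_xK_0(0,\zeta)=0,\qquad K_1(0,\zeta)=0.$$

We claim that $\ell\equiv0$ also when $\alpha=2$; compare \cite{po}. The function $\ell$ does not depend on the chart. At the center of a normal chart it is a multiple of the spherical mean of the third term of the symbol. By naturality, this is an $O(n)$-invariant linear function of the curvature tensor, hence a universal multiple of the scalar curvature. By \eqref{eq:covariance}, the Green function of $w^{4/\alpha}g$ differs from $G(x,y)/(w(x)w(y))$ by a smooth kernel, so a conformal change multiplies $\ell$ by $w^{-2}$. The scalar curvature can be made to vanish at any given point by a conformal change, and the claim follows.

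Now \eqref{eq:local} is a consequence of Taylor's formula in $x$, because $\nabla_yG=-\nabla_\zeta K$, \ $(\nabla_x+\nabla_y)G=\nabla_xK$ and $|\zeta|\leq|x|+|y|$. Taking $x=0$ in \eqref{eq:local} we obtain \eqref{eq:global}.
\end{proof}

To a smooth vector field $X$ on $M$ we associate the operator $\cA$ and the kernel $\cK$ given by
$$\cA v:=Xv+\frac{\alpha}{2n}(\operatorname{div}X)\,v\qquad\text{and}\qquad\cK(x,y):=(\cA_x+\cA_y)G(x,y).$$

\begin{lemma}\label{lem:pohozaev}
\begin{itemize}
\item[$(i)$] For every positive $u\in C^\infty(M)$ and every $F\in C(M)$,
$$\frac{1}{p+1}\int_M(Xf)u^{p+1}=-\int_Mfu^p\cA u\qquad\text{and}\qquad\int_MF\,\cA(GF)=\frac12\iint_{M\times M}\cK\,FF.$$
\item[$(ii)$] $|\cK|\leq C\|X\|_{C^1}\,d^{-\alpha}$ on $M\times M$.
\item[$(iii)$] If $X(x)=Lx$ in normal coordinates on a ball of radius at most $R_0$, where $L$ is a matrix of norm at most $1$, then for $x,y$ in this ball
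$$\Big|\cK(x,y)+c_0\alpha\,\frac{L\omega\cdot\omega-\frac1n\operatorname{tr}L}{|x-y|^{\alpha}}\Big|\leq C\,\frac{|x|^2+|y|^2}{|x-y|^\alpha}.$$
\end{itemize}
The constant $C$ depends only on $g$ and $k$.
\end{lemma}

\begin{proof}
The first identity in $(i)$ holds because $u^p\cA u=\frac1{p+1}\operatorname{div}(u^{p+1}X)$. As $\alpha+1<n$, we may differentiate $GF$ under the integral sign, and the second identity follows from the symmetry of $G$. In a chart,
$$X(x)\cdot\nabla_x+X(y)\cdot\nabla_y=X(x)\cdot(\nabla_x+\nabla_y)+(X(y)-X(x))\cdot\nabla_y.$$
Together with \eqref{eq:local} in a chart centered at $x$, this gives $(ii)$. In the situation of $(iii)$ the same formula bounds the contribution of $E$. The contribution of $c_0|x-y|^{-\alpha}$ is computed directly, using $\operatorname{div}X=\operatorname{tr}L+O(|x|^2)$.
\end{proof}

\section{A bound for the total mass}\label{sec:mass}

If $\ker P$ contains a nonnegative function $\kappa\not\equiv0$, then every solution of \eqref{eq:problem} satisfies $\int_Mfu^p\kappa=0$, so no positive function can be prescribed. In this case Theorem \ref{thm:positive} is trivial. Therefore, in this section and in Section \ref{sec:positive} we assume that
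\begin{equation}\label{eq:kernel}
\text{every nontrivial element of $\ker P$ changes sign.}
\end{equation}
Given $u\in C^\infty(M)$ with $u\geq0$ and $Pu\geq0$, we set
$$F:=Pu,\qquad\mu:=\int_MF,\qquad\Phi(x):=\int_Md(x,y)^{-\alpha}F(y).$$

\begin{lemma}\label{lem:ball}
There are $r_*>0$ and $C>0$, depending only on $g$ and $k$, such that every such $u$ satisfies
\begin{equation}\label{eq:Phi}
\|\Pi u\|_{C^1}\leq C\mu\qquad\text{and}\qquad\Phi\leq C(u+\mu)\quad\text{on }M,
\end{equation}
and $u\geq\mu/C$ on some ball of radius $r_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:kernel}, the function $\kappa\mapsto\|\min\{\kappa,0\}\|_{L^1}$ has a positive minimum on the unit sphere of the finite dimensional space $\ker P$. Since $\Pi u\geq-GF$, we get $\|\Pi u\|_{C^1}\leq C\|GF\|_{L^1}\leq C\mu$. The second inequality in \eqref{eq:Phi} then follows from \eqref{eq:representation} and \eqref{eq:global}.

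Next, $\mu=\int_MuP1\leq C'\int_Mu$ with $C':=1+\|P1\|_{L^\infty}$. For $t>0$ the kernel $G_t:=\min\{G,t\}$ equals $t$ near the diagonal, so it is Lipschitz. By \eqref{eq:global} we may fix $t$ such that $\int_M(G-G_t)(\cdot,y)\leq\frac1{2C'}$ for all $y\in M$. The function $v:=\Pi u+G_tF$ satisfies $v\leq u$ and $\int_Mv\geq\frac{\mu}{2C'}$, and its Lipschitz constant is at most $C\mu$. Hence $v\geq\mu/C$ on a ball of fixed radius centered at a maximum point of $v$.
\end{proof}

For a nonempty finite set $Z\subset M$ we write $\delta(x):=d(x,Z)$.

\begin{lemma}\label{lem:mass}
Let $\beta>0$ and let $f$ be a smooth positive function such that
\begin{equation}\label{eq:spread}
\int_{B_{r_*}(x)}f\geq\beta\int_Mf\qquad\text{for all \ }x\in M.
\end{equation}
Then every solution of \eqref{eq:problem} satisfies
$$\mu^2+\int_M\delta^2\Phi F\leq C\int_M\delta^2uF,$$
where $C$ depends only on $g$, $k$, $\beta$ and the cardinality of $Z$.
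\end{lemma}

\begin{proof}
Split $M$ into Borel sets $M_z$, $z\in Z$, such that $\delta=d(\cdot,z)$ on $M_z$. As $\alpha\geq2$, for $x,y\in M_z$ we have $d(x,y)^\alpha\leq C(\delta(x)^2+\delta(y)^2)$. Therefore,
\begin{equation}\label{eq:cells}
\mu^2\leq C\sum_{z\in Z}\iint_{M_z\times M_z}FF\leq C\int_M\delta^2\Phi F.
\end{equation}
Integrating $F=fu^p$ over the ball given by Lemma \ref{lem:ball} and using \eqref{eq:spread}, we obtain $\mu^p\int_Mf\leq C\mu$. So, for $\eps\in(0,1)$,
$$\int_{\{u<\eps\mu\}}F\leq\eps^p\mu^p\int_Mf\leq C\eps^p\mu.$$
By \eqref{eq:Phi}, $\Phi\leq C\mu$ on $\{u<\eps\mu\}$ and $\Phi\leq C\eps^{-1}u$ on its complement. Thus,
$$\int_M\delta^2\Phi F\leq C\eps^{-1}\int_M\delta^2uF+C\eps^p\mu^2.$$
If $\eps$ is small enough, \eqref{eq:cells} allows us to absorb the last term.
\end{proof}

\section{An inequality along parallel lines}\label{sec:lines}

The results in this section are Euclidean.

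\begin{lemma}\label{lem:lines}
Let $U$ be a bounded convex open subset of $\R^n$ and $e$ be a unit vector such that the chords of $U$ parallel to $e$ have length at most $l$. Let $D>\operatorname{diam}U$ and let $\gamma\in C^1(0,D)$ be nonincreasing, with $|\gamma(r)|+r|\gamma'(r)|\leq Cr^{-\alpha}$. Assume that $F,h\in C(\overline U)$ are positive, that $h$ is concave on every chord parallel to $e$, and that for some constant $m\geq0$
$$v(x):=\int_U\gamma(|x-y|)F(y)\dd y\leq h(x)F(x)^{1/p}+m\qquad\text{for all \ }x\in\overline U.$$
Then, with $r=|x-y|$,
\begin{align*}
\iint_{U\times U}\Big(\gamma(r)+\frac{r\gamma'(r)}2(\omega\cdot e)^2\Big)FF\dd x\dd y
&\leq\frac p{p+1}\int_UhF^{\frac{p+1}p}\dd x\\
&\quad+\frac l2\int_{\partial U}hF^{\frac{p+1}p}\dd\sigma+m\int_UF\dd x.
\end{align*}
\end{lemma}

\begin{proof}
Write $x=te+\xi$ with $\xi\in e^\perp$. For $s>0$ and $\xi\in e^\perp$, the set $\{t:te+\xi\in U,\ F(te+\xi)>s\}$ is a disjoint union of open intervals. For each one of them, $I$, we denote by $c_I$ its midpoint and by $a_I,b_I\in\overline U$ the points that correspond to its ends. If $x\in U$ and $0<s<F(x)$, let $c(x,s)$ be the midpoint of the interval that contains $t$. This is a bounded measurable function. Since $\alpha+1<n$, we have that $v\in C^1(\overline U)$ and all the integrals below converge absolutely. We estimate
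$$\cI:=\int_0^\infty\int_{e^\perp}\sum_I\frac{|I|}2\big(v(a_I)+v(b_I)\big)\dd\xi\dd s$$
from both sides.

At an end that lies in $U$ we have $F=s$, so $v\leq s^{1/p}h+m$ there. At an end that lies on $\partial U$ the same bound holds after adding $hF^{1/p}$. For given $s$, a point $x\in\partial U$ is an end of at most one interval, and only if $s\leq F(x)$. By concavity, $\frac{|I|}2(h(a_I)+h(b_I))\leq\int_Ih\dd t$. Since $\int_0^Fs^{1/p}\dd s=\frac p{p+1}F^{(p+1)/p}$, we conclude that $\cI$ does not exceed the right-hand side of the asserted inequality.

On the other hand,
$$\frac{|I|}2\big(v(a_I)+v(b_I)\big)=\int_I\big(v+(t-c_I)\,\partial_ev\big)\dd t,$$
and, consequently,
$$\cI=\int_U\big(v+(x\cdot e)\,\partial_ev\big)F\dd x-\cD,\qquad\text{where}\quad\cD:=\int_U\int_0^{F(x)}c(x,s)\,\partial_ev(x)\dd s\dd x.$$
Inserting the definition of $v$ and symmetrizing in $x$ and $y$, we see that the first term is the left-hand side of the asserted inequality. It remains to show that $\cD\leq0$. The same symmetrization expresses $2\cD$ as an integral, over two levels and two lines $\xi\neq\xi'$, of a sum of terms of the form
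$$(c_I-c_J)\int_I\int_J\eta(t-t')\dd t'\dd t,\qquad\text{where}\quad\eta(\tau):=\frac{\mathrm d}{\mathrm d\tau}\,\gamma\Big(\sqrt{\tau^2+|\xi-\xi'|^2}\Big).$$
We extend $\eta$ by zero. It is odd, and nonpositive for $\tau>0$. Let $N$ be the convolution of the characteristic functions of $I-c_I$ and $J-c_J$, which is even and nonincreasing on $[0,\infty)$. With $\lambda:=c_I-c_J$, the term above equals
$$\int_0^\infty\eta(\tau)\,\lambda\big(N(\tau-\lambda)-N(\tau+\lambda)\big)\dd\tau\leq0.$$
Hence $\cD\leq0$, as claimed.
\end{proof}

We shall use this lemma for the directions in the set
$$\Sigma:=\Big\{e=(e_1,\ldots,e_n)\in\R^n:\ |e|=1,\ \ e_1\geq\tfrac1{2\sqrt n}\Big\}.$$

\begin{lemma}\label{lem:matrix}
If $S$ is a symmetric trace-free matrix, $\eps\geq0$, and $Se\cdot e\geq-\eps$ for all $e\in\Sigma$, then $|S|\leq C\eps$, with $C$ depending only on $n$.
\end{lemma}

\begin{proof}
By homogeneity and compactness it is enough to treat the case $\eps=0$. Fix an orthonormal basis whose vectors have first component $1/\sqrt n$. Every orthonormal basis close to it is contained in $\Sigma$ and, as $\operatorname{tr}S=0$, each one of its vectors satisfies $Se\cdot e=0$. So this quadratic form vanishes on an open subset of the unit sphere, and $S=0$.
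\end{proof}

\section{Nonexistence for positive functions}\label{sec:positive}

By \eqref{eq:local} there is $C_1>0$ such that, in any normal chart,
\begin{equation}\label{eq:C1}
\Big|G(x,y)\sqrt{\det g(y)}-\frac{c_0}{|x-y|^\alpha}\Big|\leq c_0C_1\frac{|x|^2+|x-y|^2}{|x-y|^\alpha}\qquad\text{if \ }|x|,|y|\leq R_0.
\end{equation}
Consider a nonempty finite set $Z\subset M$, a number $R>0$ with $6R\leq R_0$ and $128\,C_1R^2\leq1$, and a smooth vector field $X$. We call $(Z,R,X)$ \emph{admissible} if the balls $B_{4R}(z)$, $z\in Z$, are pairwise disjoint and on each one of them, in suitable normal coordinates $x=(x_1,x')$ centered at $z$, we have $X(x)=L_zx$ for a diagonal matrix $L_z$ with diagonal entries $\pm1$. We say that $z$ is a \emph{saddle} if $L_z$ is not a multiple of the identity.

\begin{lemma}\label{lem:criterion}
Let $(Z,R,X)$ be admissible and $\beta>0$. There is $A\geq1$, depending only on $g$, $k$, $R$, $\beta$, the cardinality of $Z$ and an upper bound for $\|X\|_{C^1}$, with the following property. Let $f$ be a smooth positive function that satisfies \eqref{eq:spread}, set $a:=X\log f$, and assume that
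\begin{itemize}
\item[$(f_1)$] $a\geq A\delta^2$ on $M$.
\end{itemize}
Assume also that there are $0<w_1<w_2\leq R$ and a continuous function $b\geq0$ with $\int_{w_1}^{w_2}b\geq Aw_2$ such that, for every saddle $z$, the following statements hold in $B_{4R}(z)$:
\begin{itemize}
\item[$(f_2)$] $a\geq A$ if $|x_1|\geq w_1$, and $a\geq b(|x_1|)$ if $w_1\leq|x_1|\leq w_2$;
\item[$(f_3)$] the function $h:=f^{-1/p}/(1-C_1|x|^2)$ satisfies $\partial_e^2h\leq0$ if $|x_1|\leq w_2$ and $e\in\Sigma$.
\end{itemize}
Then the problem \eqref{eq:problem} has no solution.
\end{lemma}

\begin{proof}
Suppose that $u$ is a solution, and set
$$J:=\int_M(Xf)u^{p+1}=\int_Ma\,uF>0.$$
In this proof, $C$ denotes constants that depend only on the quantities listed in the statement. We will show that $J\leq CJ/A$, which is impossible if $A>C$.

We begin by choosing a neighborhood $U_z\subset B_{3R}(z)$ of each $z\in Z$. If $z$ is not a saddle, we take $U_z:=B_{3R}(z)$. If it is a saddle, then $(f_2)$ and $(f_1)$ yield
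$$\int_{w_1}^{w_2}b(s)\int_{\{|x_1|=s,\ |x'|\leq2R\}}uF\dd\sigma\dd s\leq CJ,\qquad\int_R^{2R}\int_{\{|x_1|\leq R,\ |x'|=\rho\}}uF\dd\sigma\dd\rho\leq\frac{CJ}A.$$
Hence there are $s\in[w_1,w_2]$ and $\rho\in[R,2R]$ such that the cylinder $U_z:=\{|x_1|<s,\ |x'|<\rho\}$ satisfies
\begin{equation}\label{eq:boundary}
w_2\int_{\partial U_z}uF\dd\sigma\leq\frac{CJ}A.
\end{equation}
Let $W:=M\smallsetminus\bigcup_{z\in Z}U_z$. At each point of $W$, either $\delta\geq R$ or the first inequality in $(f_2)$ applies. So $a\geq A/C$ on $W$. From $(f_1)$, Lemma \ref{lem:mass} and \eqref{eq:Phi} we get
\begin{equation}\label{eq:errors}
\mu^2+\int_M\delta^2uF+\int_M\delta^2\Phi F+\int_W\Phi F\leq\frac{CJ}A.
\end{equation}
As the sets $U_z$ are at distance at least $R$ from each other, it follows that
\begin{equation}\label{eq:cross}
\iint_{(M\times M)\smallsetminus\bigcup_z(U_z\times U_z)}d^{-\alpha}FF\leq2\int_W\Phi F+C\mu^2\leq\frac{CJ}A.
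\end{equation}

By Lemma \ref{lem:pohozaev}$(i)$ and \eqref{eq:representation},
$$\frac J{p+1}=-\frac12\iint_{M\times M}\cK\,FF-\int_MF\,\cA(\Pi u),$$
and the last term is bounded by $C\mu^2$ because of \eqref{eq:Phi}. Define the symmetric trace-free matrices
$$S_z:=\iint_{U_z\times U_z}\Big(\omega\otimes\omega-\frac1n\mathrm{Id}\Big)\frac{FF}{|x-y|^\alpha}\dd x\dd y.$$
Using Lemma \ref{lem:pohozaev}$(ii)$ and $(iii)$, the estimates \eqref{eq:errors} and \eqref{eq:cross}, and $\sqrt{\det g(x)}=1+O(|x|^2)$, we obtain
\begin{equation}\label{eq:reduced}
J\leq C\sum_{z\in Z}|\operatorname{tr}(L_zS_z)|+\frac{CJ}A.
\end{equation}
Only the saddles contribute to this sum.

Fix a saddle $z$ and a direction $e\in\Sigma$, and write $U:=U_z$ and $r=|x-y|$. We apply Lemma \ref{lem:lines} with the function $h$ in $(f_3)$, with $l:=4\sqrt n\,w_2$, and with
$$\gamma(r):=c_0(1-2C_1r^2)\,r^{-\alpha},$$
which is nonincreasing on $(0,8R)$. Since $C_1|x|^2\leq\frac12$ on $\overline U$, \eqref{eq:C1} gives $G(x,y)\sqrt{\det g(y)}\geq(1-C_1|x|^2)\gamma(r)$ on $\overline U\times\overline U$. As $G\geq-C$ and $|\Pi u|\leq C\mu$, we deduce from \eqref{eq:representation} that
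$$(1-C_1|x|^2)\,v\leq u+C\mu=f^{-1/p}F^{1/p}+C\mu\qquad\text{on \ }\overline U.$$
So the hypotheses of the lemma hold with $m=C\mu$. Note that $hF^{(p+1)/p}=uF/(1-C_1|x|^2)$. In view of \eqref{eq:boundary} and \eqref{eq:errors}, the lemma yields
\begin{equation}\label{eq:from_lines}
c_0\iint_{U\times U}\Big(1-\frac\alpha2(\omega\cdot e)^2\Big)\frac{FF}{r^\alpha}\dd x\dd y\leq\frac p{p+1}\int_UuF\dd x+\frac{CJ}A.
\end{equation}
On the other hand, by \eqref{eq:representation}, \eqref{eq:global}, \eqref{eq:Phi}, \eqref{eq:C1}, \eqref{eq:errors} and \eqref{eq:cross},
$$\int_UuF\dd x\leq c_0\iint_{U\times U}\frac{FF}{r^\alpha}\dd x\dd y+\frac{CJ}A.$$
We insert this in \eqref{eq:from_lines} and recall that $\frac p{p+1}=1-\frac\alpha{2n}$. The result is
$$\frac{c_0\alpha}2\,S_ze\cdot e\geq-\frac{CJ}A\qquad\text{for every \ }e\in\Sigma.$$
Lemma \ref{lem:matrix} shows that $|S_z|\leq CJ/A$. Then \eqref{eq:reduced} gives $J\leq CJ/A$, and the proof is complete.
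\end{proof}
\medskip

\begin{proof}[Proof of Theorem \ref{thm:positive}]
We may assume \eqref{eq:kernel}. Let $r_*$ be as in Lemma \ref{lem:ball}. Take a finite set that meets every ball of radius $r_*/2$, and a smooth function that equals $-d(\cdot,z)^2$ near each point $z$ of this set and is negative elsewhere. After a small perturbation away from these points we obtain a Morse function $\vp\leq0$ that has a zero in every ball of radius $r_*/2$. Let $Z$ be the set of all of its critical points.

At each $z\in Z$ choose normal coordinates such that $\vp(x)=\vp(z)+\sum_i\lambda_ix_i^2+O(|x|^3)$ with $\lambda_1\geq\cdots\geq\lambda_n$, and set $L_z:=\operatorname{diag}(\operatorname{sign}\lambda_i)$. Fix $R$ so small that $6R\leq R_0$, $128\,C_1R^2\leq1$, the balls $B_{6R}(z)$ are pairwise disjoint, and $L_zx\cdot\nabla\vp\geq c|x|^2$ on $B_{6R}(z)$ for some $c>0$. Gluing the fields $L_zx$ to the gradient of $\vp$ by means of a partition of unity, we get a vector field $X$ such that $X(x)=L_zx$ on $B_{5R}(z)$ and, after decreasing $c$,
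$$X\vp\geq2c\,\delta^2\qquad\text{on }M.$$
The triple $(Z,R,X)$ is admissible, and $Xx_1=x_1$ on $B_{5R}(z)$ if $z$ is a saddle. For each saddle $z$ we fix $\theta_z\in C_c^\infty(B_{5R}(z))$ with $0\leq\theta_z\leq1$ and $\theta_z=1$ on $B_{4R}(z)$.

Let $A\geq1$ be given. The function $q(r):=2pr^2/(1-r^2)$ is increasing and not integrable on $(0,1)$. So there are $0<r_1<r_2<1$ with
$$q(r_1)\geq A\qquad\text{and}\qquad\int_{r_1}^{r_2}q\geq A.$$
We redefine $q$ for $|r|>r_2$ in such a way that it becomes smooth, even and bounded on $\R$, with $q(r)\geq A$ for $|r|\geq r_1$. Then $\psi(r):=\int_0^r\frac{q(s)}s\dd s$ is smooth, even and nonnegative, it grows at most logarithmically, and $\psi(r)=-p\log(1-r^2)$ for $|r|\leq r_2$. For large $T$ we set $w:=T^{-2}$ and
\begin{equation}\label{eq:f}
f:=\exp\Big(T\vp+\sum_{z\text{ saddle}}\theta_z\,\psi\big(\tfrac{x_1}w\big)\Big).
\end{equation}
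The sum lies between $0$ and $C_A\log T$, where $C_A$ does not depend on $T$. We verify the hypotheses of Lemma \ref{lem:criterion} for $T$ large enough, depending on $A$.

The zeros of $\vp$ are nondegenerate maxima, and $\vp$ is negative on the support of each $\theta_z$. Hence there are $c',C'>0$, independent of $A$ and $T$, such that
$$\int_{B_{r_*}(x)}f\geq c'\,T^{-n/2}\quad\text{for all }x\in M\qquad\text{and}\qquad\int_Mf\leq C'\,T^{-n/2},$$
provided $T$ is large enough. So \eqref{eq:spread} holds with $\beta:=c'/C'$, which does not depend on $A$.

Next, we have that
$$a=T\,X\vp+\sum_{z\text{ saddle}}\Big(\theta_z\,q\big(\tfrac{x_1}w\big)+(X\theta_z)\,\psi\big(\tfrac{x_1}w\big)\Big).$$
The terms that contain $X\theta_z$ are $O(\log T)$ and vanish where $\delta<4R$. Thus, for large $T$,
$$a\geq cT\delta^2+\sum_{z\text{ saddle}}\theta_z\,q\big(\tfrac{x_1}w\big).$$
This gives $(f_1)$ and $(f_2)$ with $w_i:=wr_i$ and $b(s):=q(s/w)$. Observe that $\int_{w_1}^{w_2}b\geq Aw\geq Aw_2$.

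Finally, if $z$ is a saddle, $|x|\leq4R$ and $|x_1|\leq w_2$, then
$$h=\Big(1-\frac{x_1^2}{w^2}\Big)\exp\eta,\qquad\text{where}\quad\eta:=-\frac Tp\,\vp-\log(1-C_1|x|^2).$$
The first and second derivatives of $\eta$ are $O(T)$. Therefore, for $e\in\Sigma$ and large $T$,
\begin{equation}\label{eq:strict}
\exp(-\eta)\,\partial_e^2h\leq-\frac1{2nw^2}+\frac{CT}w+CT^2=-\frac{T^4}{2n}+CT^3+CT^2<0,
\end{equation}
which gives $(f_3)$. Since $(Z,R,X)$ and $\beta$ do not depend on $A$, we may take $A$ as in Lemma \ref{lem:criterion}. It follows that \eqref{eq:problem} has no solution.

To prove the second statement, let $A_0$ be the constant given by Lemma \ref{lem:criterion} for $\beta/2$ and the bound $2\|X\|_{C^1}$, and construct $f$ as above with $A=4A_0$. By $(f_1)$, each $z\in Z$ is a nondegenerate critical point of $f$. So a smooth function $\tilde f$ that is $C^2$-close to $f$ has a critical point $\tilde z$ close to $z$. Transport the chosen frame from $z$ to $\tilde z$ along the shortest geodesic. Using cut-off functions we obtain a diffeomorphism $\Psi$ of $M$ that maps each $B_{4R}(z)$ onto $B_{4R}(\tilde z)$ preserving the normal coordinates, and that tends smoothly to the identity as $\tilde f\to f$ in $C^2$. The triple $(\Psi(Z),R,\Psi_*X)$ is admissible. As $\tilde f\circ\Psi\to f$ in $C^2$, and the gradients of both functions and the field $X$ vanish on $Z$, we have that
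$$|X\log(\tilde f\circ\Psi)-a|\leq o(1)\,\delta^2\leq\tfrac12a.$$
Moreover, the strict inequality \eqref{eq:strict} is preserved. Hence, if $\tilde f$ is close enough to $f$, it satisfies the hypotheses of Lemma \ref{lem:criterion} for this triple, with $\beta/2$, $A_0$ and $b/2$ in place of $\beta$, $A$ and $b$. This completes the proof.
\end{proof}

\begin{remark}
\emph{Naturality and conformal covariance were used only to remove the logarithmic term in Lemma \ref{lem:green}. So, if $n>2k+2$, Theorem \ref{thm:positive} holds for every formally self-adjoint differential operator with smooth real coefficients and leading term $(-\Delta)^k$.}
\end{remark}

\section{Nonexistence in $Q$-flat classes}\label{sec:null}

Here $f$ may vanish outside two small sets, so no saddles are needed. The new term to be controlled is the mean value of the solution, and this is where the condition $n>2p$ comes in.

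\begin{proof}[Proof of Theorem \ref{thm:null}]
Fix $z\in M$ and normal coordinates centered at $z$. Let $\chi\geq0$ be a smooth function that vanishes on $B_{R_0}(z)$ and equals $1$ on a nonempty open set $D$. For $R\in(0,R_0/4)$, to be chosen below, let $\theta\in C_c^\infty(B_R(z))$ be radial and radially nonincreasing, with $\theta(0)=1$. For $T>0$ we define
$$f:=f_+-\chi,\qquad\text{where}\quad f_+:=\theta(x)\exp(-T|x|^2).$$
This function changes sign, and $\int_Mf<0$ if $T$ is large. Suppose that $u$ solves \eqref{eq:problem}, and set
$$F_+:=f_+u^p,\qquad F_-:=\chi u^p,\qquad\Phi_+(x):=\int_Md(x,y)^{-\alpha}F_+(y),\qquad J:=\int_{B_R(z)}|x|^2uF_+.$$
Since $\ker P$ is the space of constants, $F_+$ and $F_-$ have the same integral $\mu>0$, and
$$u=\kappa+GF_+-GF_-,$$
where $\kappa>0$ is the mean value of $u$. In what follows, all constants are independent of $T$ and $u$.

On $B_R(z)$ we have $u\geq C^{-1}\Phi_+-C\mu$ by \eqref{eq:global}, with $C$ independent of $R$, and $\Phi_+\geq(2R)^{-\alpha}\mu$. We fix $R$ so small that $\Phi_+\leq2Cu$ on $B_R(z)$. Arguing as in \eqref{eq:cells} we get
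\begin{equation}\label{eq:null_mass}
\mu^2\leq C\int_{B_R(z)}|x|^2\Phi_+F_+\leq CJ.
\end{equation}
As $\int_Du^p\leq\mu$, integrating the formula for $u$ over $D$ we obtain $\kappa\leq C(\mu^{1/p}+\mu)$. Furthermore, by H\"older's inequality and the assumption $2p<n$,
$$\mu^{\frac{p+1}p}\leq J\,\Big(\int_{B_R(z)}f_+|x|^{-2p}\Big)^{1/p}\leq CJ.$$
Therefore,
\begin{equation}\label{eq:null_mean}
\kappa\mu\leq CJ.
\end{equation}

Let $X$ be a smooth vector field, supported in $B_{2R}(z)$, such that $X(x)=-x$ on $B_R(z)$. Then $Xf\geq2T|x|^2f_+$ on $B_R(z)$ and $Xf=0$ elsewhere, and $\cA u$ vanishes on the support of $\chi$. By Lemma \ref{lem:pohozaev}$(i)$,
$$\frac{2T}{p+1}\,J\leq-\frac12\iint_{M\times M}\cK\,F_+F_++\int_MF_+\,\cA(GF_-)-\kappa\int_MF_+\,\cA1.$$
We estimate the first term by Lemma \ref{lem:pohozaev}$(iii)$ with $L=-\mathrm{Id}$. For the second one we use that the supports of $F_+$ and $F_-$ are a fixed distance apart. Together with \eqref{eq:null_mass} and \eqref{eq:null_mean}, this gives
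$$TJ\leq C\Big(\int_{B_R(z)}|x|^2\Phi_+F_++\mu^2+\kappa\mu\Big)\leq CJ.$$
Since $J>0$, the problem \eqref{eq:problem} has no solution if $T$ is large enough.
\end{proof}

\end{document}
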